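\documentclass[reqno,11pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,booktabs,graphicx}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}
\allowdisplaybreaks
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\eps}{\varepsilon}
\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}
\newcommand{\cH}{\mathcal H}
\newcommand{\cJ}{\mathcal J}
\newcommand{\cN}{\mathcal N}
\newcommand{\cP}{\mathcal P}
\newcommand{\cR}{\mathcal R}
\newcommand{\cW}{\mathcal W}
\newcommand{\bp}{\mathbf p}

\begin{document}

\title[Dissipation-induced blowup for CGL equations]
{Dissipation-induced blowup for complex Ginzburg--Landau equations at every supercritical power}
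\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the regularity problem for the dissipative complex Ginzburg--Landau
equation $\partial_tu=(\eps+i)\Delta u+(i-\delta)|u|^pu+Ru$. For $\eps>0$ and
$\delta\ge0$, solutions are known to be globally regular if $p\le4/d$. We
prove that this threshold is sharp in every dimension. For each $p>4/d$,
including all energy-critical and energy-supercritical powers, there is a
range of small coefficients for which finite-time blowup occurs from smooth
compactly supported data on $\R^d$ and from smooth data on $\T^d$. If $d\le7$
or $p$ is even, this range contains all small $\eps>0$ and $\delta\ge0$. The
collapse is caused by the dissipation: its self-similar profiles are close to
the Schr\"odinger ground state or to a thin soliton ring, as predicted by
Plech\'a\v c and \v Sver\'ak. The construction rests on a resolvent estimate
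that is uniform in the viscosity. It therefore also gives blowup for the
Schr\"odinger equation with small nonlinear damping, for every intercritical
power and for every even supercritical power. No computer assistance is used.

\medskip
\noindent\textbf{Keywords}: Complex Ginzburg--Landau equation, self-similar
blowup, nonlinear damping, inviscid limit.

\smallskip
\noindent\textbf{Mathematics Subject Classification (2020).} Primary 35Q56;
Secondary 35B44, 35C06, 35Q55.
\end{abstract}

\maketitle

\section{Introduction}

We study singularity formation for complex Ginzburg--Landau equations in which
both the diffusion and the nonlinearity dissipate mass. Up to the
mass-critical power, viscosity keeps every solution regular. Above it, viscous
singularities have been constructed only for a few exponents, and the known
examples have infinite mass. It is natural to ask whether smooth data of
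finite mass can blow up as soon as the power is supercritical. We prove that
they can, in every dimension and for every such power, both in the whole space
and on the torus.

The complex Ginzburg--Landau (CGL) equation considered here is
\begin{equation}\label{eq:cgl}
 \partial_tu=A\Delta u+Cf(u)+Ru,\qquad x\in\Omega,
\end{equation}
where $\Omega=\R^d$ or $\Omega=\T^d=\R^d/(2\pi\mathbb Z)^d$, and
\[
 A=\eps+i,\qquad C=i-\delta,\qquad f(u)=|u|^pu,\qquad
 \eps,\delta\ge0,\qquad R\in\R.
\]
For $\eps=\delta=R=0$ it is the focusing nonlinear Schr\"odinger equation
(NLS). See \cite{AK} for the physical background. Solutions obey
\begin{equation}\label{eq:mass}
 \frac12\frac{\mathrm d}{\mathrm dt}\|u\|_2^2
 +\eps\|\nabla u\|_2^2+\delta\|u\|_{p+2}^{p+2}=R\|u\|_2^2 .
\end{equation}
If $\eps>0$, the analogous computation bounds $\|u\|_{q_1}$ for
$0\le q_1-2\le\eps/|A|$. For $p\le4/d$ this is a subcritical bound, and it
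gives global regularity. For $p>4/d$ the known regularity theorems restrict
the coefficients; see \cite{DGL,GV}. The remaining case has long served as a
model for the Navier--Stokes regularity problem \cite{BCDGG,DGL,PS}. The blowup
results of \cite{MZ,CDW} do not apply to it, because there the nonlinearity
produces mass.

For $R=0$, self-similar solutions have the form
\begin{equation}\label{eq:selfsim}
 u(t,x)=\lambda(t)^{-\frac2p-\frac{i\omega}\kappa}\,U\Bigl(\frac x{\lambda(t)}\Bigr),
 \qquad\lambda(t)=\sqrt{2\kappa(T-t)},
\end{equation}
where $\kappa>0$, $\omega\in\R$, and the profile solves
\begin{equation}\label{eq:profile}
 HU=(1+i\delta)f(U),\qquad
 H=-(1-i\eps)\Delta+\omega-i\kappa\Bigl(\frac2p+y\cdot\nabla\Bigr).
\end{equation}
Plech\'a\v c and \v Sver\'ak \cite{PS} computed branches of profiles that start
at NLS profiles, turn around, and return to $\eps=0$ with $\kappa\to0$. They
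conjectured that in this limit the odd branches converge to radial bound
states, while the even ones separate into solitons that move off to infinity.
For $p=2$, Budd, Rottsch\"afer, and Williams \cite{BRW} described this limit by
formal asymptotics. Rottsch\"afer \cite{Ro} proved the existence of multi-bump
profiles for $p=2$ and $2<d<4$, under conditions on the coefficients. Dahne
and Figueras \cite{DF} gave computer-assisted proofs for parts of the branches
of \cite{PS} when $(d,p)=(1,4.6)$ or $(3,2)$. Recently, Dahne and \v Sver\'ak
\cite{DS} showed that one of the cubic singularities has more than one
continuation. All these solutions have infinite mass, and truncation to
compactly supported data is left for future work in \cite{DS}.

When $\eps=0<\delta$, equation \eqref{eq:cgl} is the NLS with nonlinear
damping. Antonelli, Carles, and Sparber \cite{ACS} proved global existence in
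the energy space for sufficiently strong damping. Antonelli and Shakarov
\cite{AS} proved stable blowup for weak damping when $d\le3$ and $p$ is
slightly larger than $4/d$. They note that the question is open for general
$4/d<p\le4/(d-2)_+$. For self-similar profiles of the undamped equation, see
\cite{BMR,DoS,DF}. Table~\ref{tab} summarizes the dissipative results.

\begin{table}[ht]
\centering
\caption{Blowup results for \eqref{eq:cgl} with $\eps,\delta\ge0$.}\label{tab}
\footnotesize
\resizebox{\textwidth}{!}{
\begin{tabular}{@{}lcccc@{}}
\toprule
Reference & Dimension and power & Coefficients & Data & Method\\
\midrule
\cite{PS} & $(1,4.6)$, $(3,2)$ & Along branches & Infinite mass & Partly numerical\\
\cite{BRW} & $2<d<4$, $p=2$ & Along branches & Infinite mass & Formal, numerical\\
\cite{Ro} & $2<d<4$, $p=2$ & Small, restricted & Infinite mass & Analytic\\
\cite{AS} & $d\le3$, $p$ near $4/d$ & $\eps=0$, $\delta$ small & Open set in $H^1$ & Modulation\\
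\cite{DF} & $(1,4.6)$, $(3,2)$ & $\delta=0$, along branches & Infinite mass & Computer-assisted\\
\textbf{This paper} & \textbf{All $d$, all $p>4/d$} & \textbf{Small, with \eqref{eq:hyp}}
 & $C_c^\infty(\R^d)$, $C^\infty(\T^d)$ & \textbf{Analytic}\\
\bottomrule
\end{tabular}}
\end{table}

\subsection{Main results}

Throughout, $d\ge1$ and $p>4/d$. We write
\[
 h=\eps+\delta,\qquad s_c=\frac d2-\frac2p>0,\qquad
 j=\lfloor s_c\rfloor,\qquad m=\frac{d(p+2)}{d-2j}.
\]
As a map of $\R^2$, the nonlinearity $f$ is of class $C^k$ if $k<p+1$ or if
$p$ is an even integer. We fix any $N\ge1$ and assume that
\begin{equation}\label{eq:hyp}
 f\in C^j\qquad\text{or}\qquad\eps\ge\delta^N .
\end{equation}
The first alternative holds if $d\le7$, if $s_c<2$, or if $p$ is even. In
these cases no relation between $\eps$ and $\delta$ is imposed.

\begin{theorem}[Blowup with viscosity]\label{thm:A}
Let $d\ge1$ and $p>4/d$. There is $h_0=h_0(d,p,N)>0$ with the following
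property. Let $\eps>0$ and $\delta\ge0$ satisfy $h\le h_0$ and
\eqref{eq:hyp}. Let $R\in\R$ and $\Omega\in\{\R^d,\T^d\}$. Then there are a
nonzero solution $U\in C_0(\R^d)$ of \eqref{eq:profile} and, for every small
$T>0$, a datum $u_0\in C_c^\infty(\Omega)$ whose classical solution exists on
$[0,T)$ and satisfies
\begin{equation}\label{eq:conv}
 \sup_{x\in\Omega}\Bigl|\lambda(t)^{\frac2p+\frac{i\omega}\kappa}u(t,x)
 -U\bigl(x/\lambda(t)\bigr)\Bigr|\to0\qquad\text{as }t\uparrow T.
\end{equation}
Here $\T^d$ is identified with $[-\pi,\pi)^d$. In particular,
$(T-t)^{1/p}\|u(t)\|_\infty$ has a finite positive limit.
\end{theorem}

Thus \eqref{eq:cgl} is globally regular for all $\eps,\delta>0$ if and only if
$p\le4/d$. The same construction applies without viscosity.

\begin{theorem}[Blowup with nonlinear damping]\label{thm:B}
Let $d\ge1$ and $p>4/d$, and assume that $f\in C^{j+1}$. This holds if
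$s_c<1$, if $d\le5$, or if $p$ is even. Let $\eps=0$, $0<\delta\le h_0(d,p)$,
and $R\in\R$. Then there are a nonzero solution $U\in L^m(\R^d)$ of
\eqref{eq:profile} and, for every small $T>0$, a solution
$u\in C([0,T);H^{j+1}(\R^d))$ of \eqref{eq:cgl} with
$u(0)\in C_c^\infty(\R^d)$ such that
\[
 \lambda(t)^{\frac2p+\frac{i\omega}\kappa}u(t,\lambda(t)\,\cdot)\to U
 \quad\text{in }L^m,\qquad\|u(t)\|_{H^{j+1}}\to\infty
 \qquad\text{as }t\uparrow T.
\]
\end{theorem}

Both theorems are deduced from an existence result for profiles. There are two
families:
\begin{itemize}
\item[(G)] \emph{Ground state profiles}, for $s_c<1$. We set $n=d$, $\nu=0$,
and $\xi=y$.
\item[(R)] \emph{Ring profiles}, for $d\ge2$. We set $n=1$ and
$\xi=|y|-2\nu/\kappa$, where $\nu>0$.
\end{itemize}
Since $s_c<1/2$ when $d=1$, at least one family is available for every
$(d,p)$. Let $Q$ be the positive radial $H^1$ solution of
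$-\Delta Q+Q=Q^{p+1}$ on $\R^n$, and put
\[
 \alpha=\frac{\|\nabla Q\|_2^2}{\|Q\|_2^2}=\frac{np}{2p+4-np}.
\]
To leading order, the parameters are determined by the balance laws
\begin{align}
 s_c\kappa&=\eps(\alpha+\nu^2)+\delta(1+\alpha),\label{eq:bal1}\\
 \kappa\bigl((d-1)\alpha-\nu^2\bigr)&=4\eps\alpha\nu^2
 \qquad\text{(in case (R) only)}.\label{eq:bal2}
\end{align}
They have a unique solution $(\kappa_*,\nu_*)$ of the required type; see
Lemma~\ref{lem:balance}. We fix a smooth even function
$\chi:\R\to[0,1]$ that equals $1$ on $[-1,1]$ and vanishes outside $(-2,2)$.

\begin{theorem}[Dissipation-induced profiles]\label{thm:C}
Let $p>4/d$, and consider case \textup{(G)} or \textup{(R)}. There is
$h_0=h_0(d,p,N)>0$ such that, for all $\eps,\delta\ge0$ satisfying
$0<h\le h_0$ and \eqref{eq:hyp}, equation \eqref{eq:profile} has a nonzero
radial solution $U\in C^2\cap L^m(\R^d)$, with $\omega=1+\nu^2$, of the form
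\begin{equation}\label{eq:form}
 U(y)=\chi\bigl(\tfrac12h^{1/2}|\xi|\bigr)\,e^{-i\kappa|y|^2/4}\,(Q+W)(\xi)+Z(y),
\end{equation}
where
\[
 \|W\|_{H^1(\R^n)}\lesssim h,\qquad\|Z\|_m\le\exp\bigl(-\tfrac14h^{-1/2}\bigr).
\]
Moreover, $\kappa/\kappa_*\to1$ and $\nu-\nu_*\to0$ as $h\to0$, uniformly in
$\eps/h$.
\end{theorem}

\begin{remark}
Each of these profiles may be used in Theorems~\ref{thm:A} and~\ref{thm:B}.
They have the limits predicted in \cite{PS} for the first branch and, when
$d\ge2$, for the second. For $(d,p)=(3,2)$, family (G) has
$\kappa_*=6\eps+8\delta$. If also $\delta=0$, family (R) has $\nu_*^2=1/3$ and
$\kappa_*=4\eps/3$. Since $\kappa/\omega\to0$, neither family is a small
perturbation of a fixed self-similar NLS profile. We do not prove that they are
joined to such profiles by continuous branches, and we make no claim about
their stability. We expect that \eqref{eq:hyp} can be removed.
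\end{remark}

\subsection{Main ideas and analytic difficulties}

We use a uniform kernel bound from the treatment of the inviscid limit by Gao, Xin, and
Zheng \cite{GXZ}. They dispense with Lyapunov functionals. Instead, they
estimate $e^{tA\Delta}$ uniformly as $\operatorname{Re}A\downarrow0$, and let
the errors in the coefficients act on a smooth approximate solution. This
allows the two coefficients to vary independently. Their results concern fixed
compact time intervals, whereas a soliton of unit size needs a time of order
$1/h$ to collapse. We reach that time scale by working in
similarity variables, where the collapse is a stationary state.

\smallskip
\noindent\emph{The collapse mechanism.}
The soliton $\lambda^{-2/p}Q(x/\lambda)$ has mass
$\lambda^{2s_c}\|Q\|_2^2$. When $s_c>0$, a soliton that loses mass must
therefore shrink. Inserting it into \eqref{eq:mass} with $R=0$ suggests
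$\lambda\lambda'=-\kappa_*$. For $s_c\ge1$ there is no ground state of this
type, and we place the one-dimensional soliton on a sphere of radius
$2\nu/\kappa$. The radius is then fixed by \eqref{eq:bal2}. In the proof, both
balance laws arise as solvability conditions in a Lyapunov--Schmidt reduction.
For $p=2$, relations of this kind were derived formally in \cite{BRW}.
Concentration on spheres is familiar from \cite{AMN,MRS2}, and the quadratic
phase and the cutoff in \eqref{eq:form} are as in \cite{MRS1}.

\smallskip
\noindent\emph{The far field.}
The drift $\kappa y\cdot\nabla$ is not a small perturbation, and $H$ loses
coercivity at distances of order $1/\kappa$. Parabolic bounds for $H^{-1}$
degenerate as $\eps\to0$. We integrate the uniform dispersive estimate along
the rescaled flow and obtain $\|H^{-1}\|\lesssim\kappa^{\gamma-1}$ for some
$\gamma\in(0,1)$, independently of $\eps$. This polynomial loss is harmless,
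because the core sends only an exponentially small error into the far field.
The two regions are coupled by a gluing system in the spirit of \cite{dPKW}.
Our spaces are scaling subcritical, so the double-endpoint estimate of
\cite{GXZ} is not needed.

\smallskip
\noindent\emph{Smooth localized data.}
We show that the linearized flow around a profile has only finitely many
nondecaying modes, with or without parabolic smoothing. These modes are removed
by a finite-dimensional correction of the data. This use of
finite-codimensional stability is well established; for the NLS see
\cite{Li}. No further spectral information is required.

\section{Preliminaries and nonlinear estimates}\label{sec:prelim}

We write $\|g\|_q$ for the $L^q$ norm and
$\langle g_1,g_2\rangle=\operatorname{Re}\int g_1\overline{g_2}$. Function
spaces are regarded as real spaces, and $Df$ is the real derivative of $f$. The
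space $C_0$ consists of the continuous functions that vanish at infinity. In
Sections~\ref{sec:prelim}--\ref{sec:profiles}, constants depend only on $d$,
$p$, $N$, and $\chi$.

\subsection{The ground state}

Let $\cH=H^1_{\rm rad}(\R^d)$ in case (G) and $\cH=H^1(\R)$ in case (R). In
both cases $\cH\subset L^{p+2}(\R^n)$, and the embedding is compact on bounded
sets. We use the following facts \cite{We,Kw,CGNT}. The functions $Q$,
$\nabla Q$, and $\Delta Q$ are $O(e^{-|\xi|})$. If $n=1$, so are all
derivatives of $Q$. The symmetric operator
\[
 L=-\Delta+1-Df(Q):\cH\to\cH^*
\]
is Fredholm. Its kernel is $\cN=\operatorname{span}\{iQ\}$ in case (G) and
$\cN=\operatorname{span}\{iQ,Q'\}$ in case (R). Let $\Pi$ be the
$L^2$-orthogonal projection onto $\cN$. Then
$L:(1-\Pi)\cH\to(1-\Pi)\cH^*$ has a bounded inverse. Testing the equation for
$Q$ against $Q$ gives $\|Q\|_{p+2}^{p+2}=(1+\alpha)\|Q\|_2^2$.

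\subsection{Function spaces and nonlinear estimates}

Following Cazenave and Weissler \cite{CW1}, define $q$ and the related
exponents by
\[
 \frac1q=\frac1m+\frac jd,\qquad\gamma=\frac{dp}{2m},\qquad
 \mu=\frac2p-\frac dm .
\]
Since $j\le s_c<d/2$, we have $p+2\le m<\infty$. The definition of $m$ gives
\begin{equation}\label{eq:exponents}
 \frac1{q'}=\frac pm+\frac1q,\qquad
 \gamma=d\Bigl(\frac12-\frac1q\Bigr),\qquad\mu=\frac2p(1-\gamma).
\end{equation}
The inequality $s_c<j+1$ is equivalent to $\gamma<1$. Hence $0<\gamma<1$,
$\mu>0$, $m>dp/2$, and $2<q<2d/(d-2)_+$.

For $\theta\in\{1,p,p+1\}$, let $X_\theta$ be the space of functions on $\R^d$
with finite norm
\[
 \|g\|_{X_\theta}=\sum_{k=0}^j\|\nabla^kg\|_{q(\theta,k)},\qquad
 \frac1{q(\theta,k)}=\frac\theta m+\frac kd .
\]
All these exponents lie in $(1,\infty)$, with $q(1,j)=q$ and $q(p+1,j)=q'$.
Cutting off and mollifying shows that $C_c^\infty$ is dense in $X_\theta$. By
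the Sobolev inequality, the norm is equivalent to its term with $k=j$. In
particular, $H^{j+1}\subset X_1\subset L^m$.

\begin{lemma}\label{lem:nonlinear}
We have $\|g_1g_2\|_{X_{p+1}}\lesssim\|g_1\|_{X_p}\|g_2\|_{X_1}$. If
$\Phi\in C^j(\R^2)$ is positively homogeneous of degree
$\theta\in\{p,p+1\}$, then $g\mapsto\Phi(g)$ is continuous from $X_1$ to
$X_\theta$, and
\[
 \|\Phi(g)\|_{X_\theta}\lesssim_\Phi\|g\|_{X_1}^\theta .
\]
If $f\in C^{j+1}$, then $f:X_1\to X_{p+1}$ is continuously differentiable and
is Lipschitz on bounded sets.
\end{lemma}

\begin{proof}
The first assertion follows from the Leibniz rule and H\"older's inequality.
For $l\le j$, the derivative $D^l\Phi$ is continuous and homogeneous of degree
$\theta-l$. It therefore vanishes if $l>\theta$, and is $O(|z|^{\theta-l})$
otherwise. For $g\in C_c^\infty$, the function $\nabla^k\Phi(g)$ is a sum of
terms
\[
 D^l\Phi(g)[\nabla^{k_1}g,\dots,\nabla^{k_l}g],\qquad k_1+\dots+k_l=k.
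\]
Since
\[
 \frac{\theta-l}m+\sum_{i=1}^l\Bigl(\frac1m+\frac{k_i}d\Bigr)=\frac1{q(\theta,k)},
\]
each term is bounded in $L^{q(\theta,k)}$ by a multiple of
$\|g\|_{X_1}^\theta$. By dominated convergence, each term is also a continuous
function of $g\in X_1$. The second assertion follows by density. For the last
one, apply the first two, with $\Phi=Df$, to
$f(g_1)-f(g_2)=\int_0^1Df(g_2+\tau(g_1-g_2))(g_1-g_2)\,\mathrm d\tau$.
\end{proof}

In Sections~\ref{sec:linear} and~\ref{sec:profiles} we use the pair of spaces
\begin{equation}\label{eq:XY}
 (X,Y)=\begin{cases}
 (X_1,X_{p+1})&\text{if }f\in C^j,\\
 (L^m\cap L^\infty,L^m\cap L^\infty)&\text{otherwise}.
 \end{cases}
\end{equation}
The second case occurs only if $j\ge2$, hence only for rings. There
\eqref{eq:hyp} gives $\eps\ge(h/2)^N$ for $h\le1$. In both cases
\begin{equation}\label{eq:fXY}
 X\subset L^m,\qquad Y\subset L^{(p+2)'}_{\rm loc},\qquad
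 \|f(g)\|_Y\lesssim\|g\|_X^{p+1}.
\end{equation}

\section{Uniform linear estimates in similarity variables}\label{sec:linear}

In this section $0\le\eps\le1$, $0<\kappa\le1$, and $\omega\in\R$. Let
$S_A(t)=e^{tA\Delta}$, and define
\begin{equation}\label{eq:G}
 (G(s)g)(y)=e^{-i\omega s-2\kappa s/p}\,\bigl(S_A(t_s)g\bigr)(e^{-\kappa s}y),
 \qquad t_s=\frac{1-e^{-2\kappa s}}{2\kappa}.
\end{equation}
This is a semigroup on the Schwartz class and on the tempered distributions.
It commutes with $H$, and $\partial_sG(s)=-iHG(s)$.

\subsection{Semigroup estimates}

The kernel bound in the next proof is that of \cite[Lemma~3.1]{GXZ}. We repeat
its short derivation, since we need it in all dimensions.

\begin{lemma}\label{lem:G}
For $s>0$, uniformly in $\eps$, $\kappa$, and $\omega$,
\begin{equation}\label{eq:disp}
 \|G(s)\|_{X_{p+1}\to X_1}\lesssim(s^{-\gamma}+\kappa^\gamma)e^{-\kappa\mu s}.
\end{equation}
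If $\eps>0$ and $m\le q_1\le\infty$, then
\begin{equation}\label{eq:parab}
 \|G(s)\|_{L^{q_1}\to L^{q_1}}\lesssim\eps^{-d/2}e^{-\kappa\mu s}.
\end{equation}
\end{lemma}

\begin{proof}
The kernel of $S_A(t)$ has modulus
\begin{equation}\label{eq:kernel}
 (4\pi|A|t)^{-d/2}\exp\Bigl(-\frac{\eps|x|^2}{4|A|^2t}\Bigr)\le(4\pi t)^{-d/2},
\end{equation}
and $S_A(t)$ is a contraction on $L^2$. By interpolation and
\eqref{eq:exponents},
\begin{equation}\label{eq:Lq}
 \|S_A(t)\|_{L^{q'}\to L^q}\le(4\pi t)^{-\gamma}.
\end{equation}
Applying this to $\nabla^jg$ for $g\in C_c^\infty$ and using density, we get
$\|S_A(t)\|_{X_{p+1}\to X_1}\lesssim t^{-\gamma}$. The dilation
$g\mapsto\lambda^{2/p}g(\lambda\,\cdot)$ multiplies the $X_1$ norm by
$\lambda^\mu$, and $t_s\gtrsim\min\{s,1/\kappa\}$. This proves
\eqref{eq:disp}. For \eqref{eq:parab}, note that the kernel has $L^1$ norm
$(|A|/\eps)^{d/2}$ and that $2/p-d/q_1\ge\mu$.
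\end{proof}

\subsection{The resolvent bound}

Integrating in time gives the estimate that controls the far field.

\begin{proposition}\label{prop:resolvent}
Let $(X,Y)$ be as in \eqref{eq:XY}, with $\eps>0$ in the second case. The
operator
\[
 H^{-1}F:=i\int_0^\infty G(s)F\,\mathrm ds
\]
preserves radial symmetry and satisfies
\begin{equation}\label{eq:resolvent}
 \|H^{-1}\|_{Y\to X}\lesssim
 \begin{cases}
 \kappa^{\gamma-1}&\text{if }f\in C^j,\\
 \kappa^{-1}\eps^{-d/2}&\text{otherwise}.
 \end{cases}
\end{equation}
Moreover, $HH^{-1}F=F$ for $F\in Y$. If $g\in L^1$ and $Hg\in Y$, then
$H^{-1}Hg=g$.
\end{proposition}

\begin{proof}
Since $\gamma<1$ and $\mu>0$, Lemma~\ref{lem:G} gives \eqref{eq:resolvent}.
Every tempered distribution $g$ satisfies
\begin{equation}\label{eq:identity}
 g-G(s)g=iH\int_0^sG(\sigma)g\,\mathrm d\sigma
 =i\int_0^sG(\sigma)Hg\,\mathrm d\sigma .
\end{equation}
As $s\to\infty$, we have $G(s)g\to0$ in $X$ if $g\in Y$. If $g\in L^1$, then
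$G(s)g\to0$ in $L^\infty$ by \eqref{eq:G} and \eqref{eq:kernel}. The last two
assertions follow.
\end{proof}

\section{The self-similar profiles}\label{sec:profiles}

We now prove Theorem~\ref{thm:C}, treating the two families together. We take
$\omega=1+\nu^2$ and write
\[
 r=|y|,\qquad\ell=h^{-1/2},\qquad\chi_k=\chi\bigl(|\xi|/(k\ell)\bigr).
\]

\subsection{The balance laws and the residual}

Put $e=\eps/h\in[0,1]$, $b=\kappa/h$, and $z=\nu^2$, and define
\begin{align*}
 \Gamma_1&=e(\alpha+z)+(1-e)(1+\alpha)-s_cb,\\
 \Gamma_2&=b\bigl((d-1)\alpha-z\bigr)-4e\alpha z.
\end{align*}
In case (G) we have $z=0$; the unknown parameter is $\bp=b$, and
$\Gamma=\Gamma_1$. In case (R) it is $\bp=(b,z)$, and
$\Gamma=(\Gamma_1,\Gamma_2)$. The balance laws read $\Gamma(\bp)=0$.

\begin{lemma}\label{lem:balance}
For each $e\in[0,1]$, the map $\Gamma$ has exactly one zero $\bp_*$ with
positive entries. The derivative $D\Gamma(\bp_*)$ is invertible, and $\bp_*$
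depends continuously on $e$.
\end{lemma}

\begin{proof}
Case (G) is immediate because $s_c>0$. In case (R), eliminating $b$ leaves
\[
 g(z):=\bigl[e(\alpha+z)+(1-e)(1+\alpha)\bigr]\bigl[(d-1)\alpha-z\bigr]
 -4e\alpha s_cz=0 .
\]
The function $g$ is concave, $g(0)>0$, and $g((d-1)\alpha)\le0$. It thus has a
unique positive zero $z_*$, and $g'(z_*)\le-g(0)/z_*<0$. The corresponding
$b_*$ is positive, and
\[
 \det D\Gamma(\bp_*)=s_c(b_*+4e\alpha)-e\bigl((d-1)\alpha-z_*\bigr)=-g'(z_*)>0.
\]
Continuity follows from the implicit function theorem.
\end{proof}

Let $\cP$ be the closed ball of radius $\varrho$ about $\bp_*$. Since $[0,1]$
is compact, the following holds uniformly in $e$ for every small $\varrho$.
The entries of $\bp\in\cP$ lie in a fixed compact subset of $(0,\infty)$, and
\begin{equation}\label{eq:newton}
 \bigl|\bp-D\Gamma(\bp_*)^{-1}\Gamma(\bp)-\bp_*\bigr|\le\varrho/2
 \qquad\text{for }\bp\in\cP .
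\end{equation}
From now on $\bp\in\cP$ and $h$ is small. Thus $\kappa$ is comparable to $h$.
In case (R), the radius $2\nu/\kappa$ is comparable to $1/h$, and is much
larger than $\ell$. All $o(\cdot)$ terms refer to $h\to0$ and are uniform in
$e$ and $\bp$.

On radial functions, a direct computation gives
\begin{equation}\label{eq:conj}
 e^{i\kappa r^2/4}He^{-i\kappa r^2/4}=-\Delta_\xi+1-\cD,
\end{equation}
where $\Delta_\xi$ is the Laplacian on $\R^n$ and
\begin{align*}
 \cD={}&-i\eps\Delta_\xi
 +\Bigl((1-i\eps)\frac{d-n}r-\eps\kappa r\Bigr)\partial_r\\
 &+(1+i\eps)\frac{\kappa^2r^2}4-\nu^2-i\kappa s_c-\frac{\eps\kappa d}2 .
\end{align*}
In case (R) we have $\kappa r=2\nu+\kappa\xi$. Hence, for $|\xi|\le16\ell$,
\[
 \frac{\kappa^2r^2}4-\nu^2=\nu\kappa\xi+\frac{\kappa^2\xi^2}4,\qquad
 \frac1r=\frac\kappa{2\nu}+O(h^2|\xi|).
\]
In both cases $\chi_8\cD$ is therefore an operator on $\R^n$ whose coefficients
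are $O(h^{1/2})$. After one integration by parts,
\begin{equation}\label{eq:Dsmall}
 |\langle\chi_8\cD g_1,g_2\rangle|\lesssim h^{1/2}
 \int_{\R^n}(|g_1|+|\nabla g_1|)(|g_2|+|\nabla g_2|)\,\mathrm d\xi .
\end{equation}
Since $Q$ decays exponentially, its residual is smaller:
\begin{equation}\label{eq:residual}
 \|\chi_8\cD Q+i\delta f(Q)-E\|_2\lesssim h^2,
\end{equation}
where
\[
 E=i\bigl[-\eps\Delta Q+(\eps\nu^2-\kappa s_c)Q+\delta Q^{p+1}\bigr]+E_0 .
\]
Here $E_0=0$ in case (G), while in case (R)
\[
 E_0=\Bigl(\frac{(d-1)\kappa}{2\nu}-2\eps\nu\Bigr)Q'+\nu\kappa\xi Q .
\]
Note that $\|E\|_2\lesssim h$. Using $\|\nabla Q\|_2^2=\alpha\|Q\|_2^2$ and, for
$n=1$, $\int\xi QQ'=-\frac12\|Q\|_2^2$, we find
\begin{equation}\label{eq:projections}
 \Gamma_1=\frac{\langle E,iQ\rangle}{h\|Q\|_2^2},\qquad
 \Gamma_2=\frac{2\nu\langle E,Q'\rangle}{h\|Q\|_2^2}\quad\text{(in case (R))}.
\end{equation}

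\subsection{The core problem}

We first solve the equation near the soliton, modulo $\cN$. The function
$\zeta$ below represents the influence of the far field.

\begin{proposition}\label{prop:core}
Let $h$ be small, $\bp\in\cP$, and $\|\zeta\|_{L^{p+2}(\R^n)}\le h^2$, with
$\zeta$ radial in case \textup{(G)}. There is a unique $W\in(1-\Pi)\cH$ with
$\|W\|_{H^1}\le h^{1/2}$ such that $P=Q+W$ satisfies
\begin{equation}\label{eq:core}
 (-\Delta_\xi+1-\chi_8\cD)P-(1+i\delta)f(P+\zeta)=\Xi
\end{equation}
for some $\Xi\in\cN$. Uniformly in $\zeta$,
\begin{gather}
 \|W\|_{H^1}\lesssim h,\qquad\Xi=-\Pi E+o(h),\label{eq:corebounds}\\
 \|P\|_{H^1(|\xi|>\ell)}\lesssim e^{-\ell/2}+\|\zeta\|_{p+2}^{p+1}.\label{eq:tail}
\end{gather}
\end{proposition}

\begin{proof}
Equation \eqref{eq:core} is $LW-\Xi=\cF(W)$, where
\[
 \cF(W)=\chi_8\cD(Q+W)+(1+i\delta)f(Q+W+\zeta)-f(Q)-Df(Q)W .
\]
It is equivalent to
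\begin{equation}\label{eq:corefix}
 W=L^{-1}(1-\Pi)\cF(W),\qquad\Xi=-\Pi\cF(W).
\end{equation}
The map $f:L^{p+2}\to L^{(p+2)'}$ is continuously differentiable. Together
with \eqref{eq:Dsmall}, this shows that $\cF:\cH\to\cH^*$ has Lipschitz
constant $o(1)$ on the ball $\|W\|_{H^1}\le h^{1/2}$. By \eqref{eq:residual},
$\cF(0)=E+O(h^2)$. The contraction principle gives a unique $W$ in this ball,
and $\|W\|_{H^1}\lesssim h$. Consequently $\cF(W)=E+o(h)$, which proves
\eqref{eq:corebounds}.

For \eqref{eq:tail} we use an Agmon estimate. Let
$\varphi=\frac12\min\{|\xi|,\ell\}$ and $g=e^\varphi P$, and test
\eqref{eq:core} against $e^{2\varphi}P\in\cH$. The principal term is
\[
 \langle(-\Delta_\xi+1)P,e^{2\varphi}P\rangle
 =\|\nabla g\|_2^2+\int(1-|\nabla\varphi|^2)|g|^2\ge\tfrac34\|g\|_{H^1}^2 .
\]
By \eqref{eq:Dsmall}, the term containing $\cD$ is
$O(h^{1/2})\|g\|_{H^1}^2$. Since $\|e^\varphi\Xi\|_2\lesssim1$ and
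$|f(P+\zeta)|\lesssim(Q^p+|W|^p)|P|+|\zeta|^{p+1}$, we obtain
\[
 \|g\|_{H^1}^2\lesssim\int Q^p|g|^2+(h^{1/2}+h^p)\|g\|_{H^1}^2
 +\bigl(1+e^{\ell/2}\|\zeta\|_{p+2}^{p+1}\bigr)\|g\|_{H^1}.
\]
Outside a large fixed ball, $Q^p$ is small enough for the first integral to be
absorbed. Inside that ball, the integral is $O(1)$. Hence
$\|g\|_{H^1}\lesssim1+e^{\ell/2}\|\zeta\|_{p+2}^{p+1}$. This gives
\eqref{eq:tail}, because $g=e^{\ell/2}P$ for $|\xi|>\ell$.
\end{proof}

\subsection{The far-field problem}

Set
\[
 \eta=e^{-\ell/4},\qquad\rho=\eta^{1+\min\{p,1\}},\qquad
 \mathcal B=\{Z\in X:Z\text{ is radial},\ \|Z\|_X\le\eta\}.
\]
We write $a_1\preceq a_2$ if $a_1\le h^{-K}a_2$ for some constant $K$ and all
small $h$. Any quantity that is $\preceq\rho$ is at most $\eta$ for small $h$.
By H\"older's inequality, multiplication by $\chi_k$ has norm $\preceq1$ on
$X$ and on $Y$. By \eqref{eq:hyp} and Proposition~\ref{prop:resolvent},
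\begin{equation}\label{eq:polyloss}
 \|H^{-1}\|_{Y\to X}\preceq1 .
\end{equation}

Given $(\bp,Z)\in\cP\times\mathcal B$, regard
$\zeta=\chi_2e^{i\kappa r^2/4}Z$ as a function of $\xi$. Since $m\ge p+2$, we
have $\|\zeta\|_{p+2}\preceq\eta$. Proposition~\ref{prop:core} therefore
provides $P$ and $\Xi$. Put $V=e^{-i\kappa r^2/4}P(\xi)$ and
\begin{equation}\label{eq:F}
 F=(1+i\delta)\bigl[f(\chi_2V+Z)-\chi_2f(V+\chi_2Z)\bigr]-[H,\chi_2]V .
\end{equation}

\begin{lemma}\label{lem:far}
For small $h$ we have $\|F\|_Y\preceq\rho$. Consequently
$H^{-1}F\in\mathcal B$. Moreover, $\chi_2V\in X$.
\end{lemma}

\begin{proof}
Let $j'=j$ in the first case of \eqref{eq:XY}, and $j'=0$ in the second. Let
$I$ be the set of radii on which $\ell\le|\xi|\le8\ell$. On $I$, equation
\eqref{eq:core} is an ordinary differential equation
\begin{equation}\label{eq:ode}
 P''=c_1P'+c_0P-\frac{(1+i\delta)f(P+\zeta)+\Xi}{1-i\eps}.
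\end{equation}
The coefficients $c_0$, $c_1$ and their derivatives are uniformly bounded, and
$\|\Xi\|_{C^{j'}(I)}\lesssim e^{-\ell}$. By \eqref{eq:tail},
$\|P\|_{H^1(I)}\preceq\rho$. Then \eqref{eq:ode} gives
$\|P''\|_{L^1(I)}\preceq\rho$, and hence $\|P\|_{C^1(I)}\preceq\rho$.

If $j'\ge1$, the one-dimensional Sobolev inequality gives
$\|\zeta\|_{C^{j'-1}(I)}\preceq\eta$. For $k\le j'-1$, the chain rule and
homogeneity give $\|f(g)\|_{C^k}\lesssim\|g\|_{C^k}^{p+1}$. Thus
\[
 \|P\|_{C^{k+2}(I)}\lesssim\|P\|_{C^{k+1}(I)}
 +\bigl(\|P\|_{C^k(I)}+\|\zeta\|_{C^k(I)}\bigr)^{p+1}+e^{-\ell}.
\]
By induction, $\|P\|_{C^{j'+1}(I)}\preceq\rho$. The same bound holds for $V$,
because $\kappa r\lesssim1$ on $I$.

The expression \eqref{eq:F} vanishes for $|\xi|\le2\ell$, whatever $V$ is. For
$|\xi|\ge4\ell$ it does not involve $V$. We may therefore replace $V$ in
\eqref{eq:F} by $\widetilde V=(1-\chi_1)\chi_4V$, which is supported where
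$r\in I$. The commutator $[H,\chi_2]$ is of first order, so
\[
 \|\widetilde V\|_X+\|[H,\chi_2]\widetilde V\|_Y\preceq\rho .
\]
Now \eqref{eq:fXY} gives $\|F\|_Y\preceq(\rho+\eta)^{p+1}+\rho\preceq\rho$,
and \eqref{eq:polyloss} gives $H^{-1}F\in\mathcal B$.

Finally, in case (G) we have $X=L^{p+2}\supset H^1$, so $\chi_2V\in X$. In
case (R), equation \eqref{eq:ode} holds on all of $|\xi|\le8\ell$. The
induction above shows that $P$ is of class $C^{j'+1}$ there, and again
$\chi_2V\in X$.
\end{proof}

\subsection{Existence of the profiles}

\begin{proof}[Proof of Theorem~\ref{thm:C}]
Define $\widetilde\Gamma(\bp,Z)$ by replacing $E$ with $-\Xi$ in
\eqref{eq:projections}. By \eqref{eq:corebounds},
$\widetilde\Gamma=\Gamma(\bp)+o(1)$. Moreover, $\widetilde\Gamma=0$ if and
only if $\Xi=0$. Consider the map
\[
 \Psi(\bp,Z)=\bigl(\bp-D\Gamma(\bp_*)^{-1}\widetilde\Gamma(\bp,Z),\ H^{-1}F\bigr).
\]
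By \eqref{eq:newton} and Lemma~\ref{lem:far}, it sends
$\cP\times\mathcal B$ into itself once $h$ is small in terms of $\varrho$. Fix
such $\eps$ and $\delta$. We give $\mathcal B$ the topology of
$L^1_{\rm loc}(\R^d)$, in which it is closed and convex.

\medskip
\noindent\emph{Step 1: compactness.}
The function $Z_1=H^{-1}F$ is bounded in $L^m$ and solves
\[
 (1-i\eps)\Delta Z_1=\omega Z_1-i\kappa(2/p+y\cdot\nabla)Z_1-F .
\]
The right-hand side is bounded in $W^{-1,(p+2)'}_{\rm loc}$. By elliptic
regularity, $Z_1$ is bounded in $W^{1,(p+2)'}_{\rm loc}$. The range of $\Psi$
is therefore relatively compact.

\medskip
\noindent\emph{Step 2: continuity.}
Let $(\bp_k,Z_k)\to(\bp,Z)$. The functions $\zeta_k$ are supported in a fixed
ball, are bounded in $L^{p+2}$, and converge to $\zeta$ in $L^1$. Hence
$f(P+\zeta_k)-f(P+\zeta)$ is supported in that ball and tends to zero weakly
in $L^{(p+2)'}$. By compactness of the Sobolev embedding, it tends to zero
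strongly in $\cH^*$. The operator $\chi_8\cD:\cH\to\cH^*$ depends continuously
on $\bp$. Thus $\cF_k(W)\to\cF(W)$. Since the maps in \eqref{eq:corefix} are
uniform contractions, $W_k\to W$ in $\cH$ and $\Xi_k\to\Xi$.

It follows that $F_k\to F$ locally in measure. These functions are bounded in
$Y$, so they converge weakly in $L^{m/(p+1)}$ in the first case of
\eqref{eq:XY}, and in $L^m$ in the second. For $g\in C_c^\infty$ and $s>0$, we
have $G_k(s)^*g\to G(s)^*g$ in the Schwartz class. Therefore
$\langle G_k(s)F_k,g\rangle\to\langle G(s)F,g\rangle$. Lemma~\ref{lem:G} and
dominated convergence give $H_k^{-1}F_k\to H^{-1}F$ in distributions. By
Step~1, the convergence holds in $L^1_{\rm loc}$.

\medskip
\noindent\emph{Step 3: the fixed point.}
By the Schauder--Tychonoff theorem, $\Psi$ has a fixed point. There $\Xi=0$
and $Z=H^{-1}F$. By \eqref{eq:conj} and \eqref{eq:core},
\[
 HV=(1+i\delta)f(V+\chi_2Z)\qquad\text{for }|\xi|<8\ell .
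\]
Set $U=\chi_2V+Z\in X$. Then \eqref{eq:F} gives
\[
 HU=\chi_2HV+[H,\chi_2]V+F=(1+i\delta)f(U).
\]
The function $U$ has the form \eqref{eq:form} with the stated bounds, so it is
nonzero. Since $m>\max\{dp/2,p+1\}$, the usual local elliptic bootstrap gives
$U\in C^2$. The radius $\varrho$ was arbitrary. Letting it tend to zero
slowly with $h$ yields $\kappa/\kappa_*\to1$ and $\nu-\nu_*\to0$.
\end{proof}

Since $\chi_2V\in L^1$ and $H(\chi_2V)=(1+i\delta)f(U)-F\in Y$, the last
assertion of Proposition~\ref{prop:resolvent} shows that these profiles also
satisfy
\begin{equation}\label{eq:integral}
 U=C\int_0^\infty G(s)f(U)\,\mathrm ds .
\end{equation}

\begin{remark}
In case (G), positivity of $Q$ was used only to identify the kernel of $L$.
The same proof applies to any real radial bound state for which
$-\Delta+1-(p+1)|Q|^p$ has trivial radial kernel.
\end{remark}

\section{Blowup from smooth data}\label{sec:blowup}

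We now fix $\eps$, $\delta$, $R$, and a profile from Theorem~\ref{thm:C}.
Constants may depend on all of them. We begin with a pointwise bound in the
viscous case.

\begin{lemma}\label{lem:decay}
If $\eps>0$, then $U\in C_0$ and $|U(y)|\lesssim(1+|y|)^{-1/p}$.
\end{lemma}

\begin{proof}
By \eqref{eq:kernel} and Young's inequality, for $1\le q_1\le q_2\le\infty$,
\[
 \|G(s)\|_{L^{q_1}\to L^{q_2}}\lesssim
 \bigl(1+s^{-\frac d2(\frac1{q_1}-\frac1{q_2})}\bigr)
 e^{-\kappa(\frac2p-\frac d{q_2})s}.
\]
Suppose that $U\in L^{m_1}$ with $m\le m_1<\infty$. Then \eqref{eq:integral}
gives $U\in L^{m_2}$ whenever
$0\le1/m_1-1/m_2<2/d-p/m$. The last number is positive, so we reach
$m_2=\infty$ in finitely many steps. In the last step the integrand takes
values in $C_0$. Hence $U\in C_0$.

In the norm $\|(1+|y|)^{1/p}g\|_\infty$, the operators $S_A(t)$,
$0\le t\le1/(2\kappa)$, are uniformly bounded. Thus $G(s)$ has norm
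$O(e^{-\kappa s/p})$, and $\mathcal K=C\int_0^\infty G(s)\,\mathrm ds$ is
bounded in this weighted norm as well as in $L^\infty$. Write
$|U|^p=g_1+g_2$, where $\|g_1\|_\infty$ is small and $g_2$ is continuous and
compactly supported. By \eqref{eq:integral},
$U=(1-\mathcal Kg_1)^{-1}\mathcal K(g_2U)$. The Neumann series converges in
both norms, which proves the lemma.
\end{proof}

For the rest of the paper we choose the spaces as follows. If $\eps>0$, we take
$X=Y=C_0(\R^d)$ and $a=2\kappa/p$. If $\eps=0$, we assume $f\in C^{j+1}$ and
take $X=X_1$, $Y=X_{p+1}$, and $a=\kappa\mu$. In both cases $U\in X$, the map
$f:X\to Y$ is continuously differentiable, and
\begin{equation}\label{eq:GYX}
 \|G(s)\|_{Y\to X}\lesssim(1+s^{-\gamma})e^{-as}.
\end{equation}
Let $B=C\,Df(U)$. Its matrix entries belong to $C_0$ in the first case and, by
Lemma~\ref{lem:nonlinear}, to $X_p$ in the second. Hence $B:X\to Y$ is a norm
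limit of multiplication operators with entries in $C_c^\infty$.

\subsection{The linearized flow}

When $\eps=0$, the operator $G(s)$ is not bounded on $X$. As in \cite{CW2}, we
therefore measure data by their free evolution:
\[
 \|\phi\|_{\cE}=\sup_{s\ge0}e^{as}\|G(s)\phi\|_X
 =\sup_{0\le t<1/(2\kappa)}\|S_A(t)\phi\|_X .
\]
This norm dominates the $X$ norm and is bounded by a Schwartz seminorm. Let
$\cE\subset X$ be the closure of the Schwartz class in this norm. Then
$C_c^\infty$ is dense in $\cE$, and $\|G(s)\|_{\cE\to\cE}\le e^{-as}$. For
$\phi\in\cE$, the function $G\phi:s\mapsto G(s)\phi$ is continuous with values
in $X$.

For $g\in C([0,\infty);Y)$, set
$\cJ g(s)=\int_0^sG(s-\sigma)g(\sigma)\,\mathrm d\sigma$. By \eqref{eq:GYX},
this function is continuous in $X$, and
\begin{equation}\label{eq:J}
 \|\cJ g(s)\|_{\cE}\lesssim\int_0^s\bigl(1+(s-\sigma)^{-\gamma}\bigr)
 e^{-a(s-\sigma)}\|g(\sigma)\|_Y\,\mathrm d\sigma .
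\end{equation}
Approximating $g$ by step functions with values in $C_c^\infty$ shows that
$\cJ g(s)\in\cE$. In the same way, \eqref{eq:integral} gives
\begin{equation}\label{eq:UE}
 U\in\cE,\qquad U=GU+\cJ(Cf(U)).
\end{equation}
For $\beta>0$, let $\cW(X)$ be the space of continuous $w:[0,\infty)\to X$
with finite norm $\sup_se^{\beta s}\|w(s)\|_X$. Define $\cW(Y)$ likewise.

\begin{proposition}\label{prop:linearized}
There are $\beta\in(0,\min\{a,\kappa\})$ and a bounded linear map
$\cR:\cW(Y)\to\cW(X)$ such that $w=\cR g$ satisfies
\begin{equation}\label{eq:volterra}
 w=G\phi+\cJ(Bw+g)
\end{equation}
with $\phi=w(0)\in C_c^\infty(\R^d)$.
\end{proposition}

\begin{proof}
Since $\gamma<1$, the Volterra equation \eqref{eq:volterra} has a unique
solution $w\in C([0,\infty);X)$ for every $\phi\in\cE$ and every continuous
$g$. By \eqref{eq:J}, for each $s_0>0$,
\begin{equation}\label{eq:local}
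 \sup_{s\le s_0}\|w(s)\|_{\cE}\lesssim_{s_0}
 \|\phi\|_{\cE}+\sup_{s\le s_0}\|g(s)\|_Y .
\end{equation}
Let $M:\cE\to\cE$ be the map $\phi\mapsto w(s_0)$ for $g=0$.

\medskip
\noindent\emph{Step 1: $M$ is a contraction up to a compact operator.}
We use an iterated Duhamel formula, as in Vidav \cite{Vi}. For $g=0$,
\[
 w=G\phi+\cJ(BG\phi)+\cJ\bigl(B\cJ(Bw)\bigr).
\]
By \eqref{eq:J}, the first two terms at time $s_0$ have $\cE$ norm
$O((1+s_0)e^{-as_0})\|\phi\|_{\cE}$. Fix $s_0$ so large that their sum has
norm at most $\frac12\|\phi\|_{\cE}$.

We claim that $B\cJ B:C([0,s_0];X)\to C([0,s_0];Y)$ is compact. Replace both
factors $B$ by a matrix with entries in $C_c^\infty$, and replace $G(\tau)$ by
$(1-\chi(\tau/\tau_0))G(\tau)$ with $\tau_0$ small. By \eqref{eq:GYX}, the
resulting change in operator norm can be made arbitrarily small. For $\tau>0$
the kernel of $G(\tau)$ is smooth, also when $\eps=0$. The new operator thus
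has a kernel that is smooth in all variables and compactly supported in both
space variables. It is compact by the Arzel\`a--Ascoli theorem, and the claim
follows. By \eqref{eq:J} and \eqref{eq:local}, the third term defines a compact
operator on $\cE$.

\medskip
\noindent\emph{Step 2: removal of the growing modes.}
By Step~1, the spectrum of the complexification of $M$ outside the closed disc
of radius $1/2$ consists of isolated eigenvalues of finite multiplicity.
Choose $\beta\in(0,\min\{a,\kappa\})$ so that $\vartheta=e^{-\beta s_0}>1/2$
and the circle of radius $\vartheta$ avoids the spectrum. The spectral
projections $\Pi_-$ and $\Pi_+$ for the interior and the exterior of this
circle are real. They give a splitting $\cE=\cE_-\oplus\cE_+$ with
$\dim\cE_+<\infty$. By density, $\cE_-$ has a complement
$\cE_0\subset C_c^\infty$.

Let $g\in\cW(Y)$. Denote by $g_k\in\cE$ the value at $s_0$ of the solution
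with zero datum and forcing $g(ks_0+\cdot)$. By \eqref{eq:local},
$\|g_k\|_{\cE}\lesssim\vartheta^k\|g\|_{\cW(Y)}$. The sequence
\[
 w_k=\sum_{0\le l<k}M^{k-1-l}\Pi_-g_l
 -\sum_{l\ge k}(M|_{\cE_+})^{k-1-l}\Pi_+g_l
\]
satisfies $w_{k+1}=Mw_k+g_k$ and
$\|w_k\|_{\cE}\lesssim\vartheta^k\|g\|_{\cW(Y)}$. Let $\phi$ be the projection
of $w_0$ onto $\cE_0$ along $\cE_-$, and let $w=\cR g$ be the corresponding
solution of \eqref{eq:volterra}. Then
\[
 w(ks_0)=w_k+M^k(\phi-w_0),\qquad\phi-w_0\in\cE_- .
\]
Hence $\|w(ks_0)\|_{\cE}\lesssim\vartheta^k\|g\|_{\cW(Y)}$, and
\eqref{eq:local} covers the intermediate times.
\end{proof}

\subsection{Blowup in the whole space}

Let $T>0$ be small. Write
$\lambda=\sqrt{2\kappa(T-t)}=\lambda_0e^{-\kappa s}$, where
$\lambda_0=\sqrt{2\kappa T}$, and set
\begin{equation}\label{eq:change}
 u(t,x)=e^{R(t-T)}\lambda^{-\frac2p-\frac{i\omega}\kappa}\,v(s,x/\lambda).
\end{equation}
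Equation \eqref{eq:cgl} on $[0,T)$ becomes
\begin{equation}\label{eq:v}
 (\partial_s+iH)v=C\Theta f(v),\qquad
 \Theta=e^{pR(t-T)}=1+O(\lambda^2),
\end{equation}
on $[0,\infty)$. By \eqref{eq:UE}, there are arbitrarily small $\phi\in\cE$
with $U+\phi\in C_c^\infty$.

\begin{proof}[Proof of Theorem~\ref{thm:A} for $\Omega=\R^d$ and of Theorem~\ref{thm:B}]
We look for $v=U+G\phi+w$, where
\[
 w=\cR\bigl[C\Theta f(U+G\phi+w)-Cf(U)-Bw\bigr].
\]
Recall that $f:X\to Y$ is continuously differentiable. On a ball about zero in
$\cW(X)$, the right-hand side therefore has Lipschitz constant at most $1/2$,
provided the radius, $\|\phi\|_{\cE}$, and $\lambda_0$ are small. Its value at
$w=0$ has norm $O(\|\phi\|_{\cE}+\lambda_0^2)$, because
$\beta<\min\{a,\kappa\}$. We fix the radius first, and then take $\phi$ and
$\lambda_0$ small. The contraction principle gives a solution $w$. By
\eqref{eq:UE} and \eqref{eq:volterra},
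\[
 v=Gv(0)+\cJ\bigl(C\Theta f(v)\bigr),\qquad
 \|v(s)-U\|_X\lesssim e^{-\beta s},
\]
and $v(0)=U+\phi+w(0)\in C_c^\infty$. Undoing \eqref{eq:change}, we obtain a
mild solution $u\in C([0,T);X)$ of \eqref{eq:cgl} with $u(0)\in C_c^\infty$.
It has the convergence properties stated in the two theorems. If $\eps>0$,
then $u$ is bounded on compact time intervals, and it is classical by
parabolic regularity.

It remains to prove the Sobolev regularity when $\eps=0$. Fix $T'<T$. By
Lemma~\ref{lem:nonlinear}, $|u|^p\in C([0,T'];X_p)$. Regard the Duhamel
formula as a linear Volterra equation with this potential. By
\eqref{eq:exponents} and \eqref{eq:Lq}, it is uniquely solvable both in
$C([0,T'];X)$ and in $C([0,T'];X\cap L^q)$. Hence $u\in L_t^\infty L_x^q$ and
$f(u)\in L_t^\infty L_x^{q'}$ on $[0,T']$.

Next, $f:X\to Y$ is Lipschitz on bounded sets. Gronwall's inequality for the
kernel $(t-\tau)^{-\gamma}$ gives, for $x_0\in\R^d$ and $t\le T'$,
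\[
 \|f(u)(t,\cdot+x_0)-f(u)(t)\|_Y\lesssim
 \|u(t,\cdot+x_0)-u(t)\|_X\lesssim|x_0|.
\]
Thus $\nabla^{j+1}f(u)\in L_t^\infty L_x^{q'}$. The pair $(2/\gamma,q)$ is
Schr\"odinger-admissible, so the Duhamel operator maps
$L_t^{(2/\gamma)'}L_x^{q'}$ to $C_tL_x^2$ \cite{KT}. It follows that
$u\in C([0,T'];H^{j+1})$. This solution is unique, since $H^{j+1}\subset X$.
Finally,
\[
 \|u(t)\|_{H^{j+1}}\gtrsim\|u(t)\|_m\gtrsim\lambda(t)^{-\mu}\to\infty
 \qquad\text{as }t\uparrow T.\qedhere
\]
\end{proof}

In the energy-critical case $s_c=1$, the convergence in $L^m$ shows that a
fixed amount of the $L^{2d/(d-2)}$ norm concentrates at the origin. Hence $T$
is also the maximal time of existence in $H^1$.

\subsection{Blowup on the torus}

\begin{proof}[Proof of Theorem~\ref{thm:A} for $\Omega=\T^d$]
We need a solution of \eqref{eq:v} that has period $2\pi/\lambda$ in each
variable. For a function $g$ on the cell $[-\pi/\lambda,\pi/\lambda)^d$, let
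$g^\sharp$ be its periodic extension. The operator $\partial_s+iH$ commutes
with translations by these periods, since they are fixed translations in $x$.
Let $\cW_{\rm per}$ be the space of continuous functions $z(s,y)$ with these
periods and with finite norm $\sup_{s,y}e^{\beta s}|z(s,y)|$. Put
$\psi=\chi(\lambda|y|)$. This function is supported inside the cell, and
$(\partial_s+\kappa y\cdot\nabla)\psi=0$.

Let $z\in\cW_{\rm per}$. Since $B$ vanishes at infinity, $Bz\in\cW(C_0)$. Set
$w=\cR(Bz)$, so that
\[
 (\partial_s+iH)(U+w)=Cf(U)+B(w+z).
\]
The function $v=(\psi(U+w))^\sharp+z$ then solves \eqref{eq:v}, provided that
\begin{equation}\label{eq:z}
 z=G\bigl(\psi(0)\phi\bigr)^\sharp+\cJ(F_1^\sharp+F_2^\sharp),
\end{equation}
where
\begin{align*}
 F_1&=C\Theta f\bigl(\psi(U+w)+z\bigr)-\psi\bigl[Cf(U)+B(w+z)\bigr],\\
 F_2&=2A\operatorname{div}\bigl((U+w)\nabla\psi\bigr)-A(U+w)\Delta\psi .
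\end{align*}
Since $\eps>0$, the Gaussian kernel gives
\[
 \|G(s)\|_{L^\infty\to L^\infty}
 +\|G(s)\operatorname{div}\|_{L^\infty\to L^\infty}
 \lesssim(1+s^{-1/2})e^{-as}.
\]
Also $|\nabla\psi|+|\Delta\psi|\lesssim\lambda\le\lambda_0e^{-\beta s}$. On the
unit ball of $\cW_{\rm per}$, the map $z\mapsto\cJ F_2^\sharp$ therefore has
size and Lipschitz constant $O(\lambda_0)$.

At $z=0$ we have $w=0$, and Lemma~\ref{lem:decay} gives
\[
 |F_1|\lesssim\lambda^2+\sup_{|y|\ge1/\lambda}|U(y)|^{p+1}\lesssim\lambda .
\]
The pointwise derivatives of $F_1$ with respect to $w$ and $z$ are
\[
 \psi\bigl[C\Theta Df(\psi(U+w)+z)-B\bigr]\quad\text{and}\quad
 C\Theta Df(\psi(U+w)+z)-\psi B .
\]
They tend to zero uniformly as $|w|+|z|+\lambda_0\to0$, because $Df$ is
continuous and both $(1-\psi)U$ and $(1-\psi)B$ tend to zero uniformly.
Consequently, the right-hand side of \eqref{eq:z} is a contraction of a small
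ball of $\cW_{\rm per}$ into itself, once $\phi$ and $\lambda_0$ are small.

The fixed point gives a bounded continuous solution of \eqref{eq:v} with
smooth datum
\[
 v(0)=\bigl(\psi(0)(U+\phi+w(0))\bigr)^\sharp .
\]
On the cell, $|v-U|\lesssim e^{-\beta s}+\lambda^{1/p}$. By
\eqref{eq:change}, it defines a solution of \eqref{eq:cgl} on
$[0,T)\times\T^d$. This solution is classical by parabolic regularity, and it
satisfies \eqref{eq:conv}.
\end{proof}

\begin{remark}
For $\eps>0$, this section uses only that $U\in C_0$ solves
\eqref{eq:profile} with $\kappa>0$; then \eqref{eq:integral} follows from
\eqref{eq:identity}. Smallness of the coefficients plays no role. In
particular, the viscous profiles of \cite{DF,DS} are also attained from smooth
compactly supported data and from smooth periodic data. We do not address
whether the non-uniqueness found in \cite{DS} persists for such data.
\end{remark}

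\begin{thebibliography}{99}

\bibitem{AMN}
A.~Ambrosetti, A.~Malchiodi, and W.-M. Ni, \emph{Singularly perturbed elliptic
equations with symmetry: existence of solutions concentrating on spheres, I},
Comm. Math. Phys. \textbf{235} (2003), 427--466.

\bibitem{ACS}
P.~Antonelli, R.~Carles, and C.~Sparber, \emph{On nonlinear Schr\"odinger-type
equations with nonlinear damping}, Int. Math. Res. Not. (2015), no.~3, 740--762.

\bibitem{AS}
P.~Antonelli and B.~Shakarov, \emph{On the formation of singularities for the
slightly supercritical NLS equation with nonlinear damping}, arXiv:2309.08281.

\bibitem{AK}
I.~S. Aranson and L.~Kramer, \emph{The world of the complex Ginzburg--Landau
equation}, Rev. Modern Phys. \textbf{74} (2002), 99--143.

\bibitem{BMR}
Y.~Bahri, Y.~Martel, and P.~Rapha\"el, \emph{Self-similar blow-up profiles for
slightly supercritical nonlinear Schr\"odinger equations}, Ann. Henri
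Poincar\'e \textbf{22} (2021), 1701--1749.

\bibitem{BCDGG}
M.~Bartuccelli, P.~Constantin, C.~R. Doering, J.~D. Gibbon, and
M.~Gisself\"alt, \emph{On the possibility of soft and hard turbulence in the
complex Ginzburg--Landau equation}, Phys. D \textbf{44} (1990), 421--444.

\bibitem{BRW}
C.~J. Budd, V.~Rottsch\"afer, and J.~F. Williams, \emph{Multibump, blow-up,
self-similar solutions of the complex Ginzburg--Landau equation}, SIAM J.
Appl. Dyn. Syst. \textbf{4} (2005), 649--678.

\bibitem{CDW}
T.~Cazenave, F.~Dickstein, and F.~B. Weissler, \emph{Finite-time blowup for a
complex Ginzburg--Landau equation}, SIAM J. Math. Anal. \textbf{45} (2013),
no.~1; arXiv:1206.4158.

\bibitem{CW1}
T.~Cazenave and F.~B. Weissler, \emph{The Cauchy problem for the critical
nonlinear Schr\"odinger equation in $H^s$}, Nonlinear Anal. \textbf{14}
(1990), 807--836.

\bibitem{CW2}
T.~Cazenave and F.~B. Weissler, \emph{Asymptotically self-similar global
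solutions of the nonlinear Schr\"odinger and heat equations}, Math. Z.
\textbf{228} (1998), 83--120.

\bibitem{CGNT}
S.-M. Chang, S.~Gustafson, K.~Nakanishi, and T.-P. Tsai, \emph{Spectra of
linearized operators for NLS solitary waves}, SIAM J. Math. Anal. \textbf{39}
(2007), 1070--1111.

\bibitem{DF}
J.~Dahne and J.-Ll. Figueras, \emph{Self-similar singular solutions to the
nonlinear Schr\"odinger and the complex Ginzburg--Landau equations},
arXiv:2410.05480.

\bibitem{DS}
J.~Dahne and V.~\v Sver\'ak, \emph{Non-uniqueness for the complex
Ginzburg--Landau equation}, arXiv:2609.08985.

\bibitem{dPKW}
M.~del Pino, M.~Kowalczyk, and J.~Wei, \emph{Concentration on curves for
nonlinear Schr\"odinger equations}, Comm. Pure Appl. Math. \textbf{60} (2007),
113--146.

\bibitem{DGL}
C.~R. Doering, J.~D. Gibbon, and C.~D. Levermore, \emph{Weak and strong
solutions of the complex Ginzburg--Landau equation}, Phys. D \textbf{71}
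(1994), 285--318.

\bibitem{DoS}
R.~Donninger and B.~Sch\"orkhuber, \emph{Self-similar blowup for the cubic
Schr\"odinger equation}, arXiv:2406.16597.

\bibitem{GXZ}
L.~Gao, J.~Xin, and Y.~Zheng, \emph{Singular limits for general
energy-critical complex Ginzburg--Landau equations}, arXiv:2608.24088.

\bibitem{GV}
J.~Ginibre and G.~Velo, \emph{The Cauchy problem in local spaces for the
complex Ginzburg--Landau equation. II. Contraction methods}, Comm. Math. Phys.
\textbf{187} (1997), 45--79.

\bibitem{KT}
M.~Keel and T.~Tao, \emph{Endpoint Strichartz estimates}, Amer. J. Math.
\textbf{120} (1998), 955--980.

\bibitem{Kw}
M.~K. Kwong, \emph{Uniqueness of positive solutions of $\Delta u-u+u^p=0$ in
$\R^n$}, Arch. Rational Mech. Anal. \textbf{105} (1989), 243--266.

\bibitem{Li}
Z.~Li, \emph{On stability of self-similar blowup for mass supercritical NLS},
arXiv:2304.02078.

\bibitem{MZ}
N.~Masmoudi and H.~Zaag, \emph{Blow-up profile for the complex
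Ginzburg--Landau equation}, J. Funct. Anal. \textbf{255} (2008), 1613--1666.

\bibitem{MRS1}
F.~Merle, P.~Rapha\"el, and J.~Szeftel, \emph{Stable self-similar blow-up
dynamics for slightly $L^2$ super-critical NLS equations}, Geom. Funct. Anal.
\textbf{20} (2010), 1028--1071.

\bibitem{MRS2}
F.~Merle, P.~Rapha\"el, and J.~Szeftel, \emph{On collapsing ring blow-up
solutions to the mass supercritical nonlinear Schr\"odinger equation}, Duke
Math. J. \textbf{163} (2014), 369--431.

\bibitem{PS}
P.~Plech\'a\v c and V.~\v Sver\'ak, \emph{On self-similar singular solutions of
the complex Ginzburg--Landau equation}, Comm. Pure Appl. Math. \textbf{54}
(2001), 1215--1242.

\bibitem{Ro}
V.~Rottsch\"afer, \emph{Multi-bump, self-similar, blow-up solutions of the
Ginzburg--Landau equation}, Phys. D \textbf{237} (2008), 510--539.

\bibitem{Vi}
I.~Vidav, \emph{Spectra of perturbed semigroups with applications to transport
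theory}, J. Math. Anal. Appl. \textbf{30} (1970), 264--279.

\bibitem{We}
M.~I. Weinstein, \emph{Modulational stability of ground states of nonlinear
Schr\"odinger equations}, SIAM J. Math. Anal. \textbf{16} (1985), 472--491.

\end{thebibliography}

\end{document}
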